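\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\RR{{\mathbb R}}\def\ZZ{{\mathbb Z}}\def\CC{{\mathbb C}}\def\TT{{\mathbb T}}
\def\cA{{\mathcal A}}\def\cB{{\mathcal B}}\def\cC{{\mathcal C}}
\def\cK{{\mathcal K}}\def\cL{{\mathcal L}}\def\cM{{\mathcal M}}\def\cO{{\mathcal O}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Chaos of positive measure for four point-vortices\\ in the Euler and Quasi-Geostrophic Models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This article deals with four point-vortices in the plane, for the Euler equation and for the surface quasi-geostrophic equations. The main theorem states that the initial data with a positive Lyapunov exponent form a set of positive Lebesgue measure. It holds for four identical vortices and for almost every choice of positive intensities. In particular, the flow has positive metric entropy on an open set of energy levels. The theorem follows from two other results. The first one says that, as the energy varies, the return maps of the flow approximate every area-preserving diffeomorphism of the plane. The second one provides a diffeomorphism whose metric entropy stays positive under all small area-preserving perturbations.
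\end{abstract}

\section{Introduction}

\subsection{Typical motions of point-vortices}
The point-vortex model describes sharply concentrated solutions to
\begin{equation}\tag{SQG}
\partial_t\omega+v\cdot\nabla\omega=0,\qquad v=\nabla^\perp(-\Delta)^{-s}\omega,\qquad 0<s\le1,
\end{equation}
the value $s=1$ being the two-dimensional Euler equation. Its flow preserves the Lebesgue measure, and a basic problem is to decide which behaviors are seen by this measure. Collapses are not, provided that no strict sub-cluster is neutral. This is a theorem of Godard-Cadillac~\cite{GC}, which extends one of Marchioro and Pulvirenti~\cite[Chap.\,4]{MP}. Quasi-periodic motions do have positive measure, as shown by Khanin~\cite{Kh} for Euler vortices.

The present work answers the same question for chaotic motions. Three vortices are integrable. For four identical Euler vortices, the computations of Novikov and Sedov~\cite{NS} and of Aref and Pomphrey~\cite{AP} show irregular motions on what looks like a large part of the phase space. The rigorous results, due to Ziglin~\cite{Zi}, Koiller and Carvalho~\cite{KC} and Castilla, Moauro, Negrini and Oliva~\cite{CMNO}, produce horseshoes for suitable intensities. A horseshoe has measure zero. To our knowledge it was therefore not excluded, for any choice of four intensities, that chaos is as improbable as collapse.

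The obstacle is the positive entropy problem of conservative dynamics: the expansion gained along a trajectory can be cancelled later, and elliptic islands show that this does happen. Berger and Turaev~\cite{BT} created positive metric entropy by specially designed $\cC^\infty$-small perturbations. Positive entropy of the standard map at large parameters was obtained recently by OpenAI~\cite{OA} and made effective by Slijep\v{c}evi\'c~\cite{Sl}. These results do not apply to vortices. For four identical vortices the energy is the only parameter, so that no perturbation can be designed. The proofs in~\cite{OA,Sl} use the formula of the standard map, and its strong expansion on nearly all of the phase space.

\subsection{Presentation of the model and of its reduction}
Vortices with intensities $a_j\ne0$ and positions $x_j\in\RR^2\simeq\CC$ move according to $\dot x_j=\sum_{k\ne j}a_k\nabla^\perp G_s(|x_j-x_k|)$, where $G_s$ is the Green function of $(-\Delta)^s$. Set $\nu:=1-s$, and $U(d):=d^{-\nu}/\nu$ if $\nu>0$, $U(d):=-\log d$ if $\nu=0$. After a reflection and a change of the unit of time, the equations read
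\begin{equation}\label{eq:vortex}
a_j\,\dot x_j=-i\,\frac{\partial H}{\partial\bar x_j},\qquad H:=\sum_{j<k}a_ja_k\,U\big(|x_j-x_k|^2\big).
\end{equation}
The flow $S^t$ preserves $H$, $\sum a_jx_j$ and $I:=\sum a_j|x_j|^2$. If the solution starting from $X=(x_1,\dots,x_4)$ exists for all $t\ge0$, its \emph{Lyapunov exponent} is
\[
\chi(X):=\limsup_{t\to+\infty}\frac1t\log\|DS^t(X)\|.
\]

We assume $a_1,a_2,a_3>0$ and place the fourth vortex far from the others. Let $\zeta_1,\zeta_2,\zeta_3$ and $w$ be the positions of the four vortices relative to the center of vorticity of the first three. Then $\zeta$ belongs to the symplectic space $V:=\{\zeta\in\CC^3:\sum a_j\zeta_j=0\}$. We denote by $H_3(\zeta)$ the energy of the triple and set
\[
I_3:=\sum_{j\le3}a_j|\zeta_j|^2,\qquad Q:=\sum_{j\le3}a_j\zeta_j^2,\qquad\beta:=\frac1{a_4}+\frac1{a_1+a_2+a_3}.
\]
Since $\dot w=-i\beta\,\partial H/\partial\bar w$, the quantity $\rho^{-2}:=|w|^2+\beta I_3$ is conserved. In the frame where $w>0$, the motion of $\zeta$ is Hamiltonian, and its Hamiltonian is obtained by substituting $w=(\rho^{-2}-\beta I_3)^{1/2}$ in $H$. A Taylor expansion shows that, up to a constant, it equals
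\begin{equation}\label{eq:reduced}
H_3(\zeta)+\varepsilon\,W(\zeta,\rho),\qquad\varepsilon:=\rho^{2+2\nu},\qquad W(\zeta,0)=\mathrm{const}\cdot I_3+(1+\nu)\,a_4\re Q,
\end{equation}
where $W$ is analytic up to $\rho=0$. We call this system, which has two degrees of freedom, the \emph{reduced system}. When $a_1=a_2=a_3$ we also take its quotient by the cyclic permutations of the triple, which act freely on $V\setminus\{0\}$.

\section{Main results}

\subsection{Positive measure of the chaotic motions}

\begin{theorem}[Chaos has positive measure]\label{thm:main}
Let $s\in(0,1]$. There is a set $\cA_s\subset(0,\infty)^3$ of full Lebesgue measure, containing all the triples $(a,a,a)$, such that for $(a_1,a_2,a_3)\in\cA_s$ and any $a_4\ne0$,
\[
\cL^8\big\{X\in\RR^8:\ S^tX\text{ exists for all }t\ge0\text{ and }\chi(X)>0\big\}>0.
\]
In particular this holds for four identical vortices, in the Euler model and in every quasi-geostrophic model.
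\end{theorem}

\begin{corollary}[Positive metric entropy]\label{cor:entropy}
If moreover $a_4>0$, there is an open and unbounded set of energies $h$ for which the flow on the compact manifold $\{\sum a_jx_j=0,\ I=1,\ H=h\}$ has positive Kolmogorov--Sinai entropy with respect to the microcanonical measure.
\end{corollary}

The chaotic set that we find is very small, and we do not prove that the large chaotic regions of the simulations have positive exponents. The case of five or more vortices remains open, because invariant tori no longer confine the motion.

\subsection{The return maps of four vortices}

\begin{definition}[Realized maps]\label{def:realized}
Let $f$ be a smooth area-preserving map defined on an open subset of the plane or of a cylinder. We say that $f$ is \emph{realized} if for every compact set $\cK$ of its domain there are:
\begin{itemize}
\item values $\rho_n\to0$, and embeddings $\Psi_n$ of a neighborhood of $\cK\cup f(\cK)$ into an energy level of the reduced system, which pull the symplectic form back to a non-zero constant multiple of the area form;
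\item maps $f_n$ converging to $f$ in $\cC^\infty$ near $\cK$, such that the trajectory of $\Psi_n(z)$ reaches $\Psi_n(f_n(z))$ after a positive time that depends smoothly on $z$.
\end{itemize}
\end{definition}

The class of realized maps is stable under iteration, under changes of coordinates with constant Jacobian, and under $\cC^\infty_{loc}$ limits. Here and below, area-preserving maps also preserve the orientation.

\begin{theorem}[Universality of the return maps]\label{thm:universal}
For the intensities of Theorem~\ref{thm:main}, every smooth area-preserving diffeomorphism of $\RR^2$ is realized.
\end{theorem}

Universal dynamics goes back to Turaev~\cite{Tu} and to Gonchenko, Turaev and Shilnikov~\cite{GTS}, who obtain it from homoclinic tangencies by perturbing the map freely. See~\cite{GM} for models from celestial mechanics. Its use to transplant a chaotic model into a given system is the strategy of~\cite{BT}. The difficulty here is that the intensities and the kernel are fixed. We start from one parameter and gain one more at each renormalization.

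\subsection{A robustly chaotic map}

\begin{theorem}[Robust positive exponents]\label{thm:robust}
There are a smooth area-preserving diffeomorphism $F_0$ of $\RR^2$ and a closed disc $\cB$ with the following property. For every area-preserving map $F:\cB\to\RR^2$ close enough to $F_0$ in $\cC^\infty(\cB)$, the points whose forward orbit stays in $\cB$ and satisfies $\liminf\frac1n\log\|DF^n\|\ge1$ form a set of positive area.
\end{theorem}

The proof rests on two estimates: long cancellations are rare, and the two ends of a stretch of fast growth are nearly independent. The idea that these two estimates are enough is due to~\cite{OA}, where they are proved for the standard map and combined through a balance across scales; see also~\cite{Sl}. We obtain the first one by a different argument, based on convexity, which survives perturbations. The sign condition behind it is a form of the Anosov cocycle of~\cite{HK}. We replace the balance across scales by the maximal ergodic inequality. No statement of~\cite{OA,Sl} is used.

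\section{Outlines of the proofs}
This section reduces the theorems to a series of lemmas. The lemmas are proved in Section~\ref{sec:proofs}.

\subsection{Proof of Theorem~\ref{thm:main} and of Corollary~\ref{cor:entropy}}
By Theorem~\ref{thm:universal}, for some arbitrarily small $\rho$ and some value $E$ of~\eqref{eq:reduced}, the reduced flow has a return map $F$, on a transverse disc, to which Theorem~\ref{thm:robust} applies. The same is true for all nearby $(\rho,E)$. Indeed, the disc can be moved smoothly to the nearby levels, and the induced area form $f\,dx\wedge dy$ is made standard by the coordinates $(\int_0^xf,\,y)$.

The return times on $\cB$ are bounded. The points given by Theorem~\ref{thm:robust} thus have reduced trajectories that stay in a compact set without collision. By transversality, the derivative of the reduced flow grows exponentially along them. The corresponding solutions of~\eqref{eq:vortex} are global and have $\chi>0$, since $X\mapsto\zeta$ has bounded derivative along them. They fill a set of positive Liouville measure in each level $(\rho,E)$. Integration in $E$, $\rho$, $\arg w$ and the position of the triple gives Theorem~\ref{thm:main}.

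If $a_4>0$, we rescale these levels to $I=1$. The energies obtained form an open set, which is unbounded because $\rho$ is arbitrarily small. We remove the closed null set of critical values. The corollary then follows from Pesin's formula~\cite{Pe}: for a smooth flow on a compact manifold with a smooth invariant probability, the entropy is the integral of the sum of the positive exponents.\qed

\subsection{Outline of the proof for Theorem~\ref{thm:universal}}

\subsubsection{From the vortices to the H\'enon map}

\begin{lemma}[A loop with non-zero Melnikov integral]\label{lem:melnikov}
There is a set $\cA_s$ of full measure, containing the triples $(a,a,a)$, for which the following holds when $\varepsilon=0$. Some collinear configuration, rotating with angular velocity $\Omega>0$, is a hyperbolic periodic orbit of its energy level, with positive multipliers. It has a homoclinic solution along which
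\begin{equation}\label{eq:melnikov}
\cM:=\int_\RR\Big(Q-\frac{\dot Q}{2i\Omega}\Big)\,dt\ \ne\ 0.
\end{equation}
\end{lemma}

The next two steps are classical in spirit; see~\cite{PT} for separatrix maps and~\cite{Du,MR} for tangencies and their H\'enon limit.

\begin{lemma}[Separatrix map]\label{lem:separatrix}
For these intensities there is $\Lambda>0$ such that, for every $c$, the map
\begin{equation}\label{eq:sep}
y_1=y+\sin\varphi,\qquad\varphi_1=\varphi+c-\Lambda\log y_1,
\end{equation}
defined on $\{y+\sin\varphi>0\}\subset(\RR/4\pi\ZZ)\times\RR$, is realized.
\end{lemma}

\begin{lemma}[H\'enon maps]\label{lem:henon}
All the maps $(q,p)\mapsto(q^2-b-p,\,q)$, $b\in\RR$, are realized.
\end{lemma}

\subsubsection{Chains and their folds}
A \emph{chain} of period $m$ is a recurrence
\begin{equation}\label{eq:chain}
q_j^2-b_j=c_{j-1}\,q_{j-1}+c_j\,q_{j+1},\qquad j\in\ZZ,
\end{equation}
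with $m$-periodic coefficients $b_j\in\RR$ and $c_j>0$. With $p_j:=c_{j-1}q_{j-1}$, each step is the area-preserving map
\begin{equation}\label{eq:step}
(q_j,p_j)\longmapsto(q_{j+1},p_{j+1})=\big((q_j^2-b_j-p_j)/c_j,\ c_jq_j\big).
\end{equation}
A chain is realized if the composition of the steps over one period is realized. It is \emph{symmetric} if $b_{1-j}=b_j$ and $c_{-j}=c_j$. For $k\ge1$, let $\cC_k$ be the family of symmetric chains of period $2k$ with $b_j\equiv b$. Its parameter is $t=(b,c_0,\dots,c_k)$. Let $\cC_0$ be the H\'enon family, that is $c\equiv1$ and $t=b$.

We code solutions by signs, as in the anti-integrable limit~\cite{AA}. A \emph{pattern} is a sequence $\sigma\in\{+,-,*\}^\ZZ$ in which both neighbors of every $*$ carry $-$, and every site with a sign has a neighbor that carries $+$. The sites marked $*$ are called \emph{critical}.

\begin{lemma}[Folds]\label{lem:folds}
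Let $t$ be near the half-line $\{b\ge4,\ c\equiv1\}$ and let $\sigma$ be a pattern. Given values of $q$ in $[-1,1]$ at the critical sites, the equations~\eqref{eq:chain} at the other sites have a bounded solution with signs $\sigma_j$, analytic in $t$ and in these values. If $0$ is the only critical site, then
\[
\Phi(q_0):=q_0^2-b-c_{-1}q_{-1}-c_0q_1
\]
has a non-degenerate minimum in $(-1,1)$, with value $\mu_\sigma(t)$. For $c\equiv1$ one has $\partial_b\mu_\sigma<0$, and $\mu_\sigma$ vanishes at some $b\in(4,7)$.
\end{lemma}

The equation $\mu_\sigma=0$ expresses a quadratic tangency. Fix a multiple $p\ge12$ of the period of $\cC_k$. A $p$-periodic pattern $P$ without critical sites codes a saddle, and we denote by $\ell_P(t)>0$ the logarithm of the modulus of its multiplier over $p$ steps. We write $\ell_+$ for the pattern made of $+$ only.

\begin{lemma}[Independent folds]\label{lem:independent}
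Let $k\ge0$ and $\kappa>0$. There are a parameter $t$ of $\cC_k$ and $k+1$ patterns whose functions $\mu_\sigma$ vanish at $t$ with linearly independent differentials. Moreover, for some periodic pattern $P$, the group $\ell_+(t)\ZZ+\ell_P(t)\ZZ$ meets every interval of length $\kappa$.
\end{lemma}

The proof uses the ratios $\ell_P/\ell_+$, which are the moduli of Palis~\cite{Pa}. We then build an orbit that visits the folds one after the other. The times spent between the folds give new parameters. The reflection symmetry allows one parameter to adjust two folds, as in~\cite{DGGLS}.

\begin{lemma}[Gluing]\label{lem:gluing}
If all the chains of $\cC_k$ are realized, then so are all chains of period $k+1$ and all symmetric chains of period $2(k+1)$.
\end{lemma}

\begin{lemma}[Density]\label{lem:density}
If all chains are realized, then so is every smooth area-preserving diffeomorphism of $\RR^2$.
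\end{lemma}

By Lemma~\ref{lem:henon} the family $\cC_0$ is realized. By Lemma~\ref{lem:gluing} and induction, every $\cC_k$ is realized, and hence every chain. Lemma~\ref{lem:density} concludes the proof of Theorem~\ref{thm:universal}.\qed

\subsection{Outline of the proof for Theorem~\ref{thm:robust}}

\subsubsection{The model}
We work on the cylinder $\TT\times\RR$, $\TT=\RR/\ZZ$, with coordinates $z=(\theta,y)$, and we write $|A|$ for the area of $A$. Define
\[
R_T(\theta,y):=(\theta+Ty,\,y),\qquad\iota(\theta,y):=(-\theta,y),\qquad J(\theta,y):=(1-y,\,\theta).
\]
Fix $\delta:=10^{-8}$. For a small $\epsilon_0$ chosen below, set $D:=[\epsilon_0,1-\epsilon_0]^2$ and $D':=[2\epsilon_0,1-2\epsilon_0]^2$. If $Y$ is the second component of a map $K$, set $g_K:=-\partial_yY/\partial_\theta Y$. Set also $K^*:=\iota K^{-1}\iota$.

\begin{lemma}[The kick]\label{lem:kick}
There are $\kappa>0$ and a smooth area-preserving diffeomorphism $K_0$, equal to the identity outside a compact subset of $(0,1)^2$, such that every $K$ in a $\cC^6$ neighborhood of $K_0$ satisfies
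\begin{equation}\label{eq:kick}
\|K-J\|_{\cC^2(D)}\le\epsilon_0/100\qquad\text{and}\qquad\partial_\theta^2g_K\ge\kappa\ \text{ on }D,
\end{equation}
and such that $K^*$ satisfies~\eqref{eq:kick} as well.
\end{lemma}

Let $K$ be an area-preserving map on $\TT\times[-1,2]$ in this neighborhood and let $F:=R_TK$. Assume that $F(\cO)=\cO$ for an annulus $\cO$ with
\begin{equation}\label{eq:annulus}
\TT\times[0,1]\subset\cO\subset\TT\times[-\epsilon_0,1+\epsilon_0].
\end{equation}
The map $z\mapsto z^*:=\iota Kz$ conjugates $F^{-1}$ to $F^*:=R_TK^*$, which satisfies the same assumptions. Every statement on the future therefore has a counterpart for the past. On $D$, the point $z^*$ is close to $(y,\theta)$. Hence $D_0:=\{z\in D':z^*\in D'\}$ satisfies $|\cO\setminus D_0|\le14\epsilon_0$.

In what follows $T$ is large. The constants $C$ and the terms $o(1)$, as $T\to\infty$, may depend on $K_0$ but not on $K$. The constants $C_*$ are absolute. We fix $M=CT$ such that the derivatives of $F^{\pm1}$ and $(F^*)^{\pm1}$ have norm at most $M$, and we write $z_j:=F^jz$.

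\subsubsection{Estimate of the losses of growth}
Let $E_n$ be the set of $z\in\cO$ such that $z_j\notin D_0$ for at most $33\delta n$ times $j\in[-n,n]$, and such that some unit vector $v$ satisfies
\[
|DF^n(z)v|\le M^{-(1-33\delta)n}\qquad\text{and}\qquad|DF^{-n}(z)v|\le M^{-(1-33\delta)n}.
\]

\begin{lemma}[Cancellations are rare]\label{lem:rare}
For $T$ large and all $n\ge1/(3\delta)$, one has $|E_n|\le M^{-n/200}$.
\end{lemma}

Let $A_N$ be the set of $z\in\cO$ such that $|\partial_\theta F^k(z)|<M^{(1-\delta)k}$ for some $1\le k\le N$. Let $\widetilde A_N$ be the larger set defined with $\delta/2$ in place of $\delta$. Let $A_N^*$ and $\widetilde A_N^*$ be the same sets for $F^*$, and put
\[
p_N:=\max\big(|\widetilde A_N|,|\widetilde A_N^*|\big),\qquad B_N:=(\cO\setminus D_0)\cup\{z\in A_N:\ z^*\in A_N^*\}.
\]

\begin{lemma}[Two-sided losses]\label{lem:product}
For $T$ large and all $N$, one has $|B_N|\le C_*(\epsilon_0+p_N^2)$.
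\end{lemma}

\begin{lemma}[One-sided losses]\label{lem:bootstrap}
For $T$ large and all $N$,
\[
|\widetilde A_{N+1}|\le C_*\Big(|B_N|+\sum_{n\ge1/(3\delta)}n\,|E_n|\Big).
\]
\end{lemma}

These lemmas, applied to $F$ and $F^*$, give $p_{N+1}\le C_1(\epsilon_0+p_N^2)$ for $T$ large, with an absolute constant $C_1\ge1$. We choose $\epsilon_0\le1/(4C_1^2)$, then $K_0$, and then $T$. Since $p_0=0$, induction gives $p_N\le2C_1\epsilon_0\le1/2$ for all $N$. Thus, on a subset of $\cO$ of area at least $1/2$,
\[
\|DF^k\|\ge M^{(1-\delta/2)k}\qquad\text{for all }k\ge1.
\]

Finally, the map $(\theta,y)\mapsto\sqrt{(y+2)/\pi}\,e^{-2i\pi\theta}$ turns $R_TK_0$ into a smooth area-preserving diffeomorphism $F_0$ of the plane. Let $\cB$ be the disc $\{y\le3\}$, and let $F$ be area-preserving and close to $F_0$ on $\cB$. Near the circles $y=-\epsilon_0/2$ and $y=1+\epsilon_0/2$, the map $F$ is an exact perturbation of the twist $R_T$. By Moser's twist theorem~\cite{Mo2}, it has an invariant circle near each of them. These two circles bound an annulus as in~\eqref{eq:annulus}, and $K:=R_T^{-1}F$ is close to $K_0$. This proves Theorem~\ref{thm:robust}.\qed

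\section{Technical proofs}\label{sec:proofs}

\subsection{Proofs of the lemmas on the vortex system}

\subsubsection{Proof of Lemma~\ref{lem:melnikov}}
\textbf{Step 1: the loop.} Let $d_k$ be the squared side opposite to the vortex $k$ and let $m_k:=a_1a_2a_3/a_k$. Then $H_3=\sum m_kU(d_k)$, and $I_3$ is proportional to $\sum m_kd_k$. Modulo rotations, $\{I_3=1\}$ is a sphere. The map $(d_1,d_2,d_3)$ folds it, along the equator of collinear configurations, onto a filled ellipse. On this ellipse $H_3$ is strictly convex, with its minimum at the equilateral triangle. The collisions cut the boundary into three arcs. Let $h_k$ be the minimum of $H_3$ on the arc where the vortex $k$ is in the middle.

Set $f(l):=U(l^2)+l^2$, so that $f''>0$. By homogeneity, minimizing $H_3$ on this arc amounts to minimizing $\sum m_jf(l_j)$ when $l_k$ is the sum of the two other lengths. The minimizer is therefore unique and non-degenerate. By convex duality, the $h_k$ are ordered like the numbers
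\[
\max_{\lambda>0}\Big[-\sum_jm_jf^*(-\lambda/m_j)-m_k\big(f^*(\lambda/m_k)-f^*(-\lambda/m_k)\big)\Big],
\]
where $f^*$ is the Legendre transform. Since $f'$ is strictly concave, $(f^*)'$ is strictly convex, and so $(f^*(x)-f^*(-x))/x$ is strictly increasing for $x>0$. Hence $a_k>a_j$ implies $h_k<h_j$.

At each of the three minimizers, the gradient of $H_3$ points out of the ellipse. They are thus non-degenerate saddles on the sphere. Each of them gives a rigid rotation with $\Omega=\sum m_kd_k^{-\nu}>0$. This periodic orbit is hyperbolic with positive multipliers, because on an energy level the motion of the shape is a time change of the motion on the sphere.

If $a_k$ is strictly the largest intensity, then $\{H_3=h_k\}$ is a convex closed curve that touches the boundary only at the saddle. It lifts to a homoclinic loop, and we choose the one in the upper hemisphere. If the intensities are equal, the curve touches the three saddles. Its three upper links are permuted cyclically and give one homoclinic loop in the quotient. In both cases the integrand of~\eqref{eq:melnikov} decays exponentially.

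\textbf{Step 2: equal intensities.} We may take them equal to $1$. Write $\zeta_j=(ue^{2i\pi j/3}+ve^{-2i\pi j/3})/\sqrt3$ and
\[
Z:=|u|^2-|v|^2,\qquad\psi:=\arg(u\bar v),\qquad Q=2uv=:re^{i\varphi}.
\]
Then $r^2+Z^2=I_3^2$, and the squared sides are $I_3-r\cos(\psi+2\pi k/3)$. For $I_3=1$ the saddles have squared sides $(\frac12,\frac12,2)$. The link is a graph $Z=Z(\psi)>0$ over $|\psi|<\pi/3$, even in $\psi$. Along it $\sum d_k^{-\nu}=\Omega$. Define $\kappa$ by $\sum d_k^{-1-\nu}=(1+\kappa)\Omega$. The equations of motion give
\[
\dot\varphi=-2\,\partial_{I_3}H_3=2\Omega\Big(1-\frac{\kappa Z^2}{r^2}\Big),\qquad\dot\psi=-2\,\partial_ZH_3=\frac{2\Omega\kappa Z}{r^2}.
\]

Consider, at a point of the link, the function $e(x):=\sum d_k^x-2^x-2\cdot2^{-x}$. It vanishes at $1$, $0$ and $-\nu$, with a double zero at $0$ if $\nu=0$. All the $d_k$ are less than $2$, so its coefficients change sign at most three times. By Descartes' rule it has no other zero, and it is negative for $x>1$. Hence $e(-1-\nu)$, $e'(0)$ and $e(-1)$ are non-negative. Since
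\[
d_1d_2d_3=1-\tfrac34r^2-\tfrac14r^3\cos3\psi\qquad\text{and}\qquad\sum_{j<k}d_jd_k=3-\tfrac34r^2,
\]
these three inequalities yield
\begin{equation}\label{eq:three}
\kappa\ge\tfrac12,\qquad3r^2+r^3\cos3\psi\le2,\qquad7r^2+3r^3\cos3\psi\ge4.
\end{equation}

Normalize $\varphi=0$ at $\psi=0$. Since $(r-1)e^{i\varphi}\to0$ at both ends, $\cM=\int(r-\dot\varphi/2\Omega)e^{i\varphi}dt$. That is,
\[
\Omega\,\cM=\int_0^{\pi/3}B\cos\varphi\,d\psi,\qquad B:=Z\Big(1-\frac{r^2}{\kappa(1+r)}\Big),\qquad\frac{d\varphi}{d\psi}=\frac{r^2}{\kappa Z}-Z.
\]
The first inequality in~\eqref{eq:three} gives
\[
0\le Z\Big(1-\frac{2r^2}{1+r}\Big)\le B\le Z\qquad\text{and}\qquad\Big|\frac{d\varphi}{d\psi}\Big|\le\max\Big(1,\frac2Z-3Z\Big).
\]
The second inequality gives the first row of the following table, and the other rows follow from it.
\[
\begin{array}{c|ccccc}
\psi\in&[0,\frac\pi{18}]&[\frac\pi{18},\frac\pi9]&[\frac\pi9,\frac\pi6]&[\frac\pi6,\frac{2\pi}9]&[\frac{2\pi}9,\frac\pi4]\\[2pt]\hline
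r\le&0.742&0.769&0.817&0.885&0.924\\
Z\ge&0.670&0.639&0.576&0.465&0.382\\
|d\varphi/d\psi|\le&1&1.22&1.75&2.91&4.09\\
|\varphi|\le&0.175&0.388&0.693&1.201&1.558\\
B\ge&0.246&0.211&0.152&0&0
\end{array}
\]
So $\cos\varphi>0$ on $[0,\pi/4]$, and the first three columns contribute more than $0.096$ to the integral. For $\psi=\pi/3-x$, the third inequality in~\eqref{eq:three} gives
\[
\tfrac92x^2\ge1-\cos3x\ge\frac{(1-r)(4+4r-3r^2)}{3r^3}\ge\tfrac53(1-r)\ge\tfrac56Z^2.
\]
Thus $Z\le2.33\,x$, and $[\pi/4,\pi/3]$ contributes less than $0.080$ in absolute value. Hence $\cM>0$ for all $\nu\in[0,1)$. We denote this value by $\cM_1$.

\textbf{Step 3: almost all intensities.} On the convex cone $\{a_2>a_1,a_3\}$, the saddle and its loop depend analytically on the intensities. The decay of the integrand is locally uniform for complex values of them. Hence $|\cM|^2$ is analytic on this cone, and it suffices to show that it does not vanish identically.

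Take $a_1=a_3=1$ and $a_2=1+x$ with $x\to0^+$. The loop converges to the union of the three links. The gap $h_1-h_2$ is a non-zero analytic function of $x$, so the loop spends a time $O(|\log x|)$ near the two other saddles. The modulus of the integrand is $O(x+\text{distance to the saddle})$ there. Therefore
\[
\cM=\cM_1\big(e^{i\varphi_1}+e^{i\varphi_2}+e^{i\varphi_3}\big)+o(1),
\]
where $\varphi_j$ is the argument of $Q$ in the middle of the $j$-th link. The difference $\varphi_2-\varphi_1$ is continuous in $x$ and tends to infinity with the passage time. Along a sequence where it belongs to $2\pi\ZZ$, we get $|\cM|\ge\cM_1-o(1)$. The two other cones are obtained by relabeling.\qed

\subsubsection{Proof of Lemma~\ref{lem:separatrix}}
We regard $\varepsilon$ and $\rho$ as independent parameters, and we give to~\eqref{eq:reduced} the value of $H_3$ on the loop. Near the periodic orbit we use as time the rotation angle $\alpha\in\RR/2\pi\ZZ$ conjugate to $I_3$. This gives a periodic Hamiltonian with one degree of freedom, which is autonomous when $\varepsilon=0$.

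By Moser's normal form theorem~\cite{Mo1} (see also~\cite{PT}), there are coordinates $(\xi,\eta)$, periodic in $\alpha$ and analytic in all variables and parameters, in which this Hamiltonian is a function $h(\xi\eta)=\lambda\xi\eta+\dots$ with $\lambda>0$. Thus $d\xi/d\alpha=h'\xi$ and $d\eta/d\alpha=-h'\eta$. For $\varepsilon=0$ the coordinates can be taken invariant under rotation, and $h$ is then a non-constant affine function of $I_3$. We choose the signs so that the loop leaves along $\xi>0$ and returns along $\eta>0$.

On the sections $\{\xi=\xi_0\}$ and $\{\eta=\xi_0\}$, the symplectic form is a constant multiple of $d\alpha\wedge dh$. For $h>0$, the passage near the periodic orbit, from the second section to the first, preserves $h$ and adds to $\alpha$ the amount
\[
\frac{\log(\xi_0^2/\xi\eta)}{h'(\xi\eta)}=\mathrm{const}-\frac{\log h}{\lambda_0}+O\big((h+\varepsilon)|\log h|\big),\qquad\lambda_0:=\lambda|_{\varepsilon=0}.
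\]
The passage along the loop, from the first section to the second, is analytic. For $\varepsilon=0$ it preserves $h$ and commutes with the rotations. With $c_2:=(1+\nu)a_4$, equation~\eqref{eq:reduced} gives
\[
\frac d{dt}\Big(I_3-\frac{\varepsilon c_2}\Omega\re Q\Big)=-2\varepsilon c_2\im\Big(Q-\frac{\dot Q}{2i\Omega}\Big)+O(\varepsilon\rho+\varepsilon^2),
\]
and the main term vanishes on the periodic orbit. A rotation by $\alpha$ multiplies $Q$ by $e^{2i\alpha}$. By the Poincar\'e--Melnikov formula, the passage along the loop is therefore
\[
(\alpha,h)\mapsto\Big(\alpha+\mathrm{const}+O(|h|+\varepsilon),\ h+\varepsilon A\sin(2\alpha+\alpha_0)+\varepsilon\,O(|h|+\rho+\varepsilon)\Big),
\]
where $A$ is a positive multiple of $|\cM|$.

Put $\varphi=2\alpha+\alpha_0$ and $h=\varepsilon Ay$. Up to terms that tend to $0$ in $\cC^\infty_{loc}$, the composition of the two passages is~\eqref{eq:sep} with $\Lambda=2/\lambda_0$ and $c=\mathrm{const}-\Lambda\log\varepsilon$. As $\rho\to0$ with $\varepsilon=\rho^{2+2\nu}$, the number $c$ takes every value modulo $4\pi$ infinitely often.\qed

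\subsubsection{Proof of Lemma~\ref{lem:henon}}
Let $(\varphi_2,y_2)$ be the second iterate of $(\varphi,y)$ under~\eqref{eq:sep}. Define $\varphi_*\in(0,\pi/2)$ by $\Lambda\cot\varphi_*=2$, and $c_*$ by the condition $\varphi_1=-\varphi_*$ at $(\varphi_*,0)$. For $y=0$ we have
\[
y_2=2\sin\frac{\varphi+\varphi_1}2\cos\frac{\varphi-\varphi_1}2,\qquad\varphi+\varphi_1=2\varphi+c-\Lambda\log\sin\varphi.
\]
At $(\varphi,y,c)=(\varphi_*,0,c_*)$ it follows that
\[
y_2=\partial_\varphi y_2=0,\qquad\partial_\varphi^2y_2>0,\qquad\partial_cy_2>0,\qquad\partial_\varphi\varphi_1=\partial_yy_2=-1.
\]
Let $\lambda\to0^+$ along a sequence such that $c_*-\Lambda\log\lambda\equiv2\varphi_*$ modulo $4\pi$. Given $b'\in\RR$, choose $c=c_*+O(\lambda)$ so that $y_2=\lambda+\lambda^2b'$ at $(\varphi_*,\lambda)$. In the coordinates $\varphi=\varphi_*+\lambda X$, $y=\lambda+\lambda^2Y$, the second iterate converges in $\cC^\infty_{loc}$ to
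\[
Y'=-Y+A_2X^2+A_1X+b',\qquad X'=-X+A_0-\Lambda Y',
\]
with constants $A_2>0$, $A_1$, $A_0$ that do not depend on $b'$. Along an orbit, $X_{n+1}+X_{n-1}$ is then a quadratic polynomial in $X_n$ whose constant term is arbitrary. An affine change of coordinates gives $q_{n+1}+q_{n-1}=q_n^2-b$ with any $b$.\qed

\subsection{Proofs of the lemmas on chains}

\subsubsection{Proof of Lemma~\ref{lem:folds}}
Let $c\equiv1$, $b\ge4$ and $R:=1+\sqrt{1+b}$. We have $b+2R=R^2$ and $b+\frac32-R\ge\frac94$. The map
\[
q_j\longmapsto\sigma_j\sqrt{b+c_{j-1}q_{j-1}+c_jq_{j+1}}\qquad(j\text{ non-critical})
\]
therefore preserves the box $\sigma_jq_j\in[\frac32,R]$, and it is $\frac23$-Lipschitz for the supremum norm. For nearby complex parameters and critical values, it is a $\frac34$-contraction of a complex neighborhood of the box, uniformly in $\sigma$. This gives the solution. It also shows that a change of the data at distance at least $n$ from $j$ changes $q_j$ by $O((3/4)^n)$.

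Let $0$ be the only critical site and $c\equiv1$. Then $|q_{\pm1}|\ge\sqrt{4.5}>2.12$. We differentiate~\eqref{eq:chain} and use the maximum principle, with $2|q_j|\ge3$. With a prime for $\partial/\partial q_0$, we get for $j\ne0$
\[
|q_j'|\le0.27,\qquad|q_j''|\le2(0.27)^2,\qquad|\partial_bq_j|\le1,\qquad|\partial_bq_{\pm1}|\le2/4.24.
\]
Hence $\Phi''>1$, the minimum is reached in $[-0.27,0.27]$, and $\partial_b\Phi<0$. For $b=4$ the minimum is at least $-4+2\sqrt{5.23}>0$. For $b=7$ we have $\Phi(0)\le-7+2\sqrt{7+R}<0$.\qed

\medskip
We record a formula for later use. Let $q$ and $\tilde q$ be two such solutions with $q_0=\tilde q_0$ and with the same signs at the sites $1,\dots,n-1$. Subtracting their equations gives
\begin{equation}\label{eq:fraction}
q_1-\tilde q_1=(q_n-\tilde q_n)\prod_{j=1}^{n-1}r_j,\qquad r_0=0,\quad r_j=\frac{c_j}{q_j+\tilde q_j-c_{j-1}r_{j-1}}.
\end{equation}
Here $|r_j|\le\frac12$, and for real data $r_j$ has the sign $\sigma_j$. The recursion is a contraction, so $r_j$ too depends on distant data only through exponentially small terms. Along the orbit coded by a periodic pattern $P$, the recursion has a periodic solution, and the product of the $|r_j|$ over a period is $e^{-\ell_P}$.

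\subsubsection{Proof of Lemma~\ref{lem:independent}}
\textbf{Step 1: the ratios $\vartheta_P:=\ell_P/\ell_+$ have rank $k+1$.} For $0\le i\le k$, consider the three periodic patterns whose signs $-$ lie, modulo $p$, on $\{i\}$, on $\{i+1\}$ and on $\{i,i+1\}$. Set
\[
D_i:=\ell_{\{i,i+1\}}-\ell_{\{i\}}-\ell_{\{i+1\}}+\ell_+.
\]
By scaling, a large $b$ is equivalent to $b=1$ with small couplings $c_j$. In that regime,
\[
\ell_P=\sum_{j=1}^p\Big(\log\frac2{c_j}+\frac12\log(1+c_{j-1}q_{j-1}+c_jq_{j+1})-\frac{c_j^2}4\sigma_j\sigma_{j+1}\Big)+O(|c|^3),
\]
with $q_j=\sigma_j+\frac12\sigma_j(c_{j-1}\sigma_{j-1}+c_j\sigma_{j+1})+O(|c|^2)$ and analytic remainders. At second order, the coefficient of $\sigma_i\sigma_{i+1}$ is $c_i^2/4$. So $D_i=c_i^2+O(|c|^3)$. When all the couplings are equal and tend to $0$, the matrix $c_l\,\partial_{c_l}\log(D_i/\ell_+)$ tends to twice the identity. By analyticity along the half-line, the differentials of these finitely many $\vartheta_P$ have rank at least $k+1$ outside the zero set of a non-zero analytic function $f$.

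\textbf{Step 2: change of a distant sign.} Let $\sigma$ have $0$ as its only critical site, and let it agree far away, on one side, with a periodic pattern $P$. Let $\tilde\sigma$ differ from $\sigma$ only on that side, for the first time at a large distance $n$. By~\eqref{eq:fraction}, or its mirror image,
\begin{equation}\label{eq:tail}
\mu_{\tilde\sigma}-\mu_\sigma=\pm\exp\big(-n\ell_P/p+O(1)\big).
\end{equation}
The term $O(1)$ is holomorphic in $t$ and bounded, uniformly in $n$, on a fixed complex neighborhood. Its derivatives are thus bounded as well. The sign is the product of the first $n$ signs of $\sigma$ on that side. If $P$ is one of the patterns of Step~1 and contains a $-$, both signs occur for arbitrarily large $n$: we change either the first $-$ of a period, or the $+$ located five sites before it. Beyond the change, after a few signs $+$, we may continue with any periodic pattern.

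\textbf{Step 3: the first fold.} Let $\sigma$ have its signs $-$ at $\pm1$ only, and add one more $-$ at distance $n$. By Lemma~\ref{lem:folds} and~\eqref{eq:tail}, the zero sets of the resulting functions $\mu$ are graphs $b=b_n(c)$. They converge to the graph of $\{\mu_\sigma=0\}$ without meeting it.

If $k=0$, some $\vartheta_P$ is non-constant. It then takes infinitely many values on the $b_n$, and we go to Step~5.

If $k\ge1$, the function $f$ cannot vanish identically on infinitely many of these graphs, by the principle of isolated zeros in $b$. We obtain a pattern $\sigma^1$, a zero $t_1$ of $\mu_1:=\mu_{\sigma^1}$, and patterns $P_1,\dots,P_k$ from Step~1, such that $d\mu_1,d\vartheta_1,\dots,d\vartheta_k$ are independent at $t_1$. Here $\vartheta_j:=\vartheta_{P_j}$. After a very distant change of $\sigma^1$ and a small change of $t_1$, we may assume that $\sigma^1$ ends with $P_1$ on the left and with $+$ on the right.

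\textbf{Step 4: one more fold.} Let $j\le k$. Suppose that $\mu_1,\dots,\mu_j$ vanish at $t_j$, that
\[
d\mu_1,\dots,d\mu_j,d\vartheta_j,\dots,d\vartheta_k
\]
are independent there, and that $\sigma^j$ ends with $P_j$ on the left and with $+$ on the right. We change $\sigma^j$ at distance $n$ on the left and at distance $n'$ on the right, with opposite signs in~\eqref{eq:tail}. The new pattern $\sigma^{j+1}$ is made to end with $P_{j+1}$ on the left (if $j<k$) and with $+$ on the right. Then
\[
\pm(\mu_{j+1}-\mu_j)=\exp\big(-n\ell_{P_j}/p+O(1)\big)-\exp\big(-n'\ell_+/p+O(1)\big).
\]
This difference is a non-vanishing multiple of a function $\vartheta_j-n'/n+O(1/n)$, with the error taken in $\cC^1$. Let $n\to\infty$ with $n'/n=\vartheta_j(t_j)+n^{-1/2}+O(1/n)$. The implicit function theorem gives a point $t_{j+1}$ near $t_j$ where $\mu_1,\dots,\mu_{j+1}$ vanish and where $d\mu_1,\dots,d\mu_{j+1},d\vartheta_{j+1},\dots,d\vartheta_k$ are independent. Moreover $\vartheta_j(t_{j+1})$ takes infinitely many values as $n\to\infty$.

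\textbf{Step 5: density.} In all cases we have a convergent sequence of parameters with $k+1$ independent folds, along which some $\vartheta_P$ takes infinitely many values. Among these values there is an irrational number, or there are rational numbers with arbitrarily large denominators. This gives the last assertion.\qed

\subsubsection{Proof of Lemma~\ref{lem:gluing}}
Let $m:=k+1$, and let $\tilde b_j$, $\tilde c_j$ be the coefficients of the chain to be realized. Fix $\kappa>0$, and take $t^\infty$, $\sigma^1,\dots,\sigma^m$ and $P$ from Lemma~\ref{lem:independent}. Let $X_j^\infty$ be the point where the function $\Phi$ of $\sigma^j$ is minimal, and let $2w_j>0$ be its second derivative there.

\textbf{Step 1: the pattern.} Let $N$ be large. On an interval $\{1,\dots,L\}$ we place critical sites $i_1<\dots<i_m$. The numbers $i_j$ and $L$ are multiples of $p$, of size $O(N)$. Within distance $N$ of $i_j$ we copy $\sigma^j$. We fill each remaining gap with a stretch of $N$ periods of $P$, placed between two runs of at least $N$ signs $+$.

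For a target of period $m$, we extend the pattern $L$-periodically. For a symmetric target of period $2m$, we extend it by the reflections $j\mapsto1-j$ and $j\mapsto2L+1-j$, which are symmetries of $\cC_k$. By adding an isolated $-$ if needed, we make the number of signs $-$ between consecutive critical sites even. This is automatic across an axis of reflection.

Denote by $X_j$ the value of $q$ at the $j$-th critical site $i_j$. The solution between $i_j$ and $i_{j+1}$ is a function of $(X_j,X_{j+1},t)$. The linearization of~\eqref{eq:chain} is a symmetric matrix, and therefore
\[
e_j:=\frac{\partial(c_{i_j}q_{i_j+1})}{\partial X_{j+1}}=\frac{\partial p_{i_{j+1}}}{\partial X_j}.
\]
By~\eqref{eq:fraction}, $e_j$ is $c_{i_j}$ times a product of factors $r$. It is positive. The derivatives of $\log e_j$ are $O(1)$ with respect to $X_j$ and $X_{j+1}$, and $O(N)$ with respect to $t$.

Now insert $2n$ periods of $+$ in the middle of a run, and $2n'$ periods of $P$ in the middle of the stretch. If the gap contains an axis, half of them go on each side. This decreases $\log e_j$ by $2n\ell_++2n'\ell_P+o(1)$ as $N\to\infty$, uniformly in $n,n'\ge0$. Let $\lambda:=e^{-C'N}$ with $C'$ large. By the density in Lemma~\ref{lem:independent}, we can choose $n,n'=O(N)$ in each gap so that, at $(X^\infty,t^\infty)$,
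\begin{equation}\label{eq:coupling}
\hat c_j:=\frac{e_j}{\lambda\,(w_jw_{j+1})^{1/3}}\qquad\text{satisfies}\qquad|\log\hat c_j-\log\tilde c_j|\le3\kappa.
\end{equation}

\textbf{Step 2: the rescaling.} At the critical sites, \eqref{eq:chain} becomes a system $\Phi_j(X_{j-1},X_j,X_{j+1},t)=0$. On a fixed complex neighborhood, $\Phi_j$ differs from the function $\Phi$ of $\sigma^j$ by $O((3/4)^N)$. The minima are non-degenerate and the $d\mu_j$ are independent. Hence there is $(X^*,t)$, exponentially close to $(X^\infty,t^\infty)$, where
\[
\partial_{X_j}\Phi_j=0\qquad\text{and}\qquad\Phi_j=-\lambda^2w_j^{1/3}\,\tilde b_j,\qquad j=1,\dots,m.
\]
In the symmetric case we take $X^*$ symmetric, and the same equations then hold at the mirror sites. This adjustment changes $\log\hat c_j$ by $o(1)$.

Let $\pi_j(X_j)$ be the value of $p_{i_j}$ when $X_{j-1}=X_{j-1}^*$. Introduce coordinates $(\xi_j,\eta_j)$, with constant Jacobian $\lambda^3$, by
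\[
q_{i_j}=X_j^*+\lambda\,w_j^{-1/3}\xi_j,\qquad p_{i_j}=\pi_j(q_{i_j})+\lambda^2w_j^{1/3}\eta_j.
\]
By Taylor's formula, the passage from $i_j$ to $i_{j+1}$ is given by
\[
\xi_j^2-\tilde b_j-\eta_j-\hat c_j\,\xi_{j+1}=o(1),\qquad\eta_{j+1}=\hat c_j\,\xi_j+o(1).
\]
The errors are holomorphic functions of $(\xi_j,\xi_{j+1})$ that tend to $0$ locally uniformly. Along a subsequence, the passage thus converges in $\cC^\infty_{loc}$ to a step~\eqref{eq:step}. The chain with coefficients $\tilde b_j$ and $\lim\hat c_j$ is therefore realized. By~\eqref{eq:coupling}, it remains only to let $\kappa\to0$.\qed

\subsubsection{Proof of Lemma~\ref{lem:density}}
Consider a periodic recurrence $q_{j+1}+q_{j-1}=f_j(q_j)$, where each $f_j$ is a quadratic polynomial with leading coefficient $w_j>0$. It becomes a chain once $q_j$ is translated and scaled by $w_j^{-1/3}$. Hence all the compositions of maps $(q,p)\mapsto(f(q)-p,q)$, with $\deg f\le2$ and $f''\ge0$, are realized.

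These compositions include the quarter turn, hence its inverse, hence the shears $(q,p)\mapsto(q,p-f(q))$. Conjugation by the half turn changes the sign of $f''$. They therefore form a group, which contains the affine area-preserving maps and the flow of the Hamiltonian $q^3$.

The rest is the usual argument for shears; compare~\cite{AL,Tu}. Consider the polynomial Hamiltonians whose flows, on the compact sets where they exist, are $\cC^\infty$ limits of elements of this group. By the Lie--Trotter and commutator formulas they form a Lie algebra, which is invariant under $SL_2(\RR)$. Powers of linear forms span the polynomials, and $\{q^n,q^2p\}=nq^{n+1}$. So this algebra contains all polynomials. Finally, an area-preserving diffeomorphism of $\RR^2$ is the time-one map of a time-dependent Hamiltonian. On a compact set, this Hamiltonian is approximated by one that is polynomial in $(q,p)$ and piecewise constant in time.\qed

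\subsection{Proofs of the lemmas for Theorem~\ref{thm:robust}}

\subsubsection{Proof of Lemma~\ref{lem:kick}}
In the unit square, the orbits of the Hamiltonian $\sin\pi\theta\,\sin\pi y$ are closed, and $J$ advances each of them by a quarter of its period. We let this fraction decrease smoothly to $0$ on the orbits near the boundary. This gives a compactly supported area-preserving map $\tilde J$, equal to $J$ near $D$.

Let $\Psi_t$ be the flow of a Hamiltonian with compact support in $(0,1)^2$, whose vector field near $D$ is $(-2\theta^2y,\,2\theta y^2)$. Set $K_0:=\tilde J\Psi_t$ with $t>0$ small. On $D$ we have $Y=\theta-2t\theta^2y+O(t^2)$, so $\partial_\theta^2g_{K_0}=4t+O(t^2)$. The map $J^{-1}\iota$ exchanges $\theta$ and $y$, and it conjugates $\Psi_t$ to $\Psi_{-t}$ near $D$. Hence $K_0^*=K_0$ on $D$. We take $\kappa=2t$.\qed

\subsubsection{Preliminary estimates}
The vector $DFe=(\theta',y')$ satisfies $|y'|+|\theta'-Ty'|\le C|e|$. Together with~\eqref{eq:kick}, this gives three facts.
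\begin{itemize}
\item[(a)] If $|DFe|\ge|e|$, then $DFe$ makes an angle $O(1/T)$ with the horizontal.
\item[(b)] At a point of $D$, a vector $e$ with such an angle satisfies $|DFe|\ge T|e|/2$.
\item[(c)] At a point of $D$, a vector with $|DFe|\le|e|$ makes an angle at most $1/10$ with the vertical.
\end{itemize}

Let $\gamma_0(x)$ be a curve with $|\gamma_0'|\ge1/C$ and with derivatives of order at most $5$ bounded by $C$. Set
\[
\gamma_j:=F^j\gamma_0,\qquad L_j:=|\gamma_j'|,\qquad d_j:=\log_M\frac{ML_j}{L_{j+1}}\ge0,\qquad n_j:=\frac{\gamma_j'^\perp}{L_j^2}.
\]
Since $F$ preserves the area, there are functions $\sigma_j(x)$, with $\sigma_0=0$, such that for every \emph{slope} $\sigma\in\RR$,
\begin{equation}\label{eq:slope}
DF^j(n_0+\sigma\gamma_0')=n_j+(\sigma-\sigma_j)\,\gamma_j'.
\end{equation}
Their increments are
\begin{equation}\label{eq:increment}
\Gamma_j:=\sigma_{j+1}-\sigma_j=-\frac{DF\,n_j\cdot\gamma_{j+1}'}{L_{j+1}^2}=\frac{\Gamma(\gamma_j,\gamma_j'/L_j)}{L_j^2},\qquad\Gamma(z,u):=-\frac{DFu^\perp\cdot DFu}{|DFu|^2}.
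\end{equation}
In particular $|\Gamma_j|\le M/(L_jL_{j+1})$. For $z\in D$ and $u$ nearly horizontal, we have in $\cC^3$
\begin{equation}\label{eq:Gamma}
\Gamma(z,u)=-\frac{dY(u^\perp)}{dY(u)}+O(1/T),
\end{equation}
and the main term equals $g_K(z)$ when $u$ is horizontal.

Define $N_j:=\max_{2\le r\le4}(|\gamma_j^{(r)}|/L_j)^{1/(r-1)}$ and $\Lambda_j:=\max(L_j,N_j)$. Since $R_T$ is linear, the derivatives of $F$ up to order $6$ are bounded by $CM$. The chain rule gives $|\gamma_{j+1}^{(r)}|\le CML_j\Lambda_j^{r-1}$. From this, by induction and by~\eqref{eq:increment},
\begin{equation}\label{eq:distortion}
\begin{gathered}
N_{j+1}\le CM^{d_j}\Lambda_j,\qquad\frac{\Lambda_j}{L_j}\le C\max_{0\le i\le j}\Big(\frac CM\Big)^{j-i}M^{2(d_i+\dots+d_{j-1})},\\
|\Gamma_j^{(r)}|\le C\,M^{(r+1)d_j}\,\Lambda_j^r\,L_j^{-2}\qquad(0\le r\le3).
\end{gathered}
\end{equation}
Note also that $|(\log L_j)'|\le N_j$.

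\subsubsection{Proof of Lemma~\ref{lem:rare}}
The vector $v$ in the definition of $E_n$ makes an angle at least $\pi/4$ with one of the two axes. By Fubini's theorem it suffices to fix a line $\gamma_0$ parallel to an axis, parametrized by length, and to estimate the set $E$ of those $x$ for which $\gamma_0(x)\in E_n$ with such an angle between $v$ and $\gamma_0'$. We choose one such $v$ for each $x\in E$ and normalize it as $v=n_0+\sigma\gamma_0'$.

We use the preliminary estimates for $(F,\gamma_0)$, with a superscript $+$, and for $(F^*,\iota K\gamma_0)$, with a superscript $-$. The map $\iota K$ reverses the orientation. The vector $-D(\iota K)v$ thus has the slope $\sigma_*-\sigma$, where $\sigma_*(x)$ does not depend on $v$ and is bounded in $\cC^3$. Set
\[
\Delta_{k,l}:=\sigma^+_{k+1}+\sigma^-_{l+1}-\sigma_*.
\]

\textbf{Step 1: regular times.} Fix $x\in E$ and one of the two sides. Let $v_j$ be the iterates of the vector on that side, and let $\eta:=10^{-3}$. A time $1\le k<n$ is \emph{regular} if $\gamma_k(x)\in D$, $|v_{k+1}|\le|v_k|$ and
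\begin{equation}\label{eq:pliss}
d_i+\dots+d_k\le\eta\,(k-i+1)\qquad\text{for all }0\le i\le k.
\end{equation}
Since $L_n|v_n|\ge1$, we have $\sum_{j<n}d_j\le34\delta n$. By the rising sun (Pliss) lemma, \eqref{eq:pliss} fails for at most $34\delta n/\eta$ times. Each of the two other conditions fails for at most $34\delta n$ times. So at most $n/1000$ times in $[0,n)$ are not regular.

At a regular time $k$, the vector $\gamma_k'$ is nearly horizontal by (a), and $v_k$ is nearly vertical by (c). Thus $|v_k|\le2/L_k$. By~\eqref{eq:slope}, the slope of $v_0$ differs from $\sigma_k$ by at most $2/L_k^2$. If $k+1$ and $l+1$ are regular on their respective sides, we obtain
\begin{equation}\label{eq:small}
|\Delta_{k,l}(x)|\le2\,(L^+_{k+1})^{-2}+2\,(L^-_{l+1})^{-2}.
\end{equation}

\textbf{Step 2: estimates near a regular time.} At any point where~\eqref{eq:pliss} holds with $2\eta$ in place of $\eta$, \eqref{eq:distortion} gives, for $j\le k$,
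\[
\Lambda_j\le CM^{4\eta(k-j+1)}L_j,\qquad L_j\le M^{2\eta(k-j+1)-(k-j)}L_k.
\]
It follows that
\begin{equation}\label{eq:window}
N_k\le M^{-1/2}L_k,\qquad\max_{j\le k+1}N_j\le CM^{6\eta}L_k,\qquad|\sigma_{k+1}'''|\le CM^{22\eta}L_k.
\end{equation}

Let $k$ be regular at $x$, and consider the window $|x'-x|\le M^{-1/10}/L_k(x)$. As long as all the $L_j(x')$, $j\le k+1$, stay within a factor $2$ of $L_j(x)$, condition~\eqref{eq:pliss} holds at $x'$ with $2\eta$. By~\eqref{eq:window}, the $\log L_j$ then vary by $o(1)$ only. By continuity, the comparison of the $L_j$ and the bounds~\eqref{eq:window} hold on the whole window. Up to time $k$, the iterates of the window stay at distance $o(1)$ from $\cO$, so they are well defined. In particular, $\sigma_{k+1}''$ varies by $o(1)$ on the window.

Next we differentiate~\eqref{eq:increment} twice at $x$. The term in which both derivatives fall on the position is a second derivative of $\Gamma$ in the direction $\gamma_k'/L_k$. All the other terms are $O(N_k/L_k)$. By~\eqref{eq:Gamma} and~\eqref{eq:kick},
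\begin{equation}\label{eq:convex}
\Gamma_k''(x)=\partial_\theta^2g(\gamma_k(x))+o(1)\ge\kappa/2,
\end{equation}
where $g$ is $g_K$ or $g_{K^*}$. The sign is the same on both sides, so the past cannot compensate the future.

\textbf{Step 3: convex scales.} Let $r_m:=M^{-m/10}$. We call $m\ge1$ a \emph{convex scale} of $x\in E$ if there are $k,l$ such that $k,k+1$ are regular on the side $+$, the times $l,l+1$ are regular on the side $-$, and at $x$,
\begin{equation}\label{eq:scale}
\max(L_k^+,L_l^-)\le\frac1{r_{m-1}},\qquad\min(L_{k+1}^+,L_{l+1}^-)\ge\frac1{r_{m+1}},\qquad|\Delta_{k,l}''|\ge\frac\kappa4.
\end{equation}
We claim that every $x\in E$ has at least $n/12$ convex scales $m<10n$.

Set $\lambda_j^\pm:=\log_ML_j^\pm$. These sequences start at $o(1)$, have increments at most $1$, and satisfy $\lambda_j^\pm\ge j-35\delta n$. For an integer $q\in[1,n/2]$, let $j^\pm$ be the first index with $\lambda_j^\pm\ge q$. Distinct integers $q$ give distinct indices. By Step~1, for at least $n/3$ values of $q$, all the times $j^\pm-1,\dots,j^\pm+4$ are regular. At these times the increments lie in $[1-\eta,1]$.

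Fix such a $q$ and let $k:=j^+$. The intervals $[\lambda_k^+,\lambda_{k+1}^+]$ and $[\lambda_{k+1}^+,\lambda_{k+2}^+]$ lie in $[q,q+3]$. Each of them overlaps one of the intervals $[\lambda_l^-,\lambda_{l+1}^-]$, $j^--1\le l\le j^-+3$, on a length at least $(1-\eta)/2$. Such an overlap contains three consecutive multiples of $1/10$. We obtain two scales $m\in[10q,10q+30]$ that satisfy the first two conditions of~\eqref{eq:scale}, with pairs $(k,l)$ and $(k+1,l')$ where $l'\ge l$. By~\eqref{eq:convex},
\[
\Delta_{k+1,l'}''(x)-\Delta_{k,l}''(x)\ge\kappa/2,
\]
so one of these two scales is convex. A given scale comes from at most four values of $q$. The claim follows.

\textbf{Step 4: the covering.} Consider an interval of length $r_m$, and the points of $E$ in it for which $m$ is a convex scale. They all have the same pair $(k,l)$. Indeed, let $x$ and $x'$ have indices $k<k'$. Step~2 gives $L_{k+1}^+(x')\ge1/(2r_{m+1})$, whereas~\eqref{eq:pliss} gives $L_{k+1}^+(x')\le M^\eta L_{k'}^+(x')\le M^\eta/r_{m-1}$. This is impossible, and the same argument applies to $l$.

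By Step~2, $|\Delta_{k,l}''|\ge\kappa/8$ on the whole interval. By~\eqref{eq:small}, $|\Delta_{k,l}|\le4r_{m+1}^2$ at the points considered. These points are therefore covered by $C$ intervals of length $r_{m+1}$.

Now fix the set of convex scales below $10n$, for which there are at most $2^{10n}$ choices. We cover the corresponding part of $E$ successively by intervals of lengths $r_0,r_1,\dots,r_{10n}$. At each step the total length is multiplied by at most $CM^{-1/10}$ if the scale is convex, and by at most $2$ otherwise. Hence $E$ has length at most $C^nM^{-n/120}$. The lemma follows for $T$ large.\qed

\subsubsection{Proof of Lemma~\ref{lem:product}}
We apply the preliminary estimates to horizontal lines, so that $L_j=|\partial_\theta F^j|$ and $\sigma_j$ are functions of $z$. Let $\tau(z)$ be the first $k$ such that $L_k<M^{(1-\delta)k}$, and let $k_0:=6/\delta$. If $z_j\in D$ for all $0\le j<k_0$, then $\tau>k_0$ by (a) and (b). So $|\{\tau\le k_0\}|\le C_*\epsilon_0$.

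\textbf{Step 1: stable curves.} Let $G_k:=\{z\in D:L_j\ge M^{(1-2\delta)j}\text{ for all }j\le k\}$. On $G_k$, \eqref{eq:distortion} gives $N_j\le M^{1.1j}$ for $1\le j\le k$. It also gives $|\Gamma_j|\le M^{-1.9j}$ and $|\partial_\theta\Gamma_j|\le M^{-0.9j}$ for $1\le j<k$. The term $\Gamma_0$ is controlled by~\eqref{eq:Gamma} and~\eqref{eq:kick}. Hence, for $1\le j\le k$,
\begin{equation}\label{eq:lipschitz}
|\sigma_j|+|\partial_\theta\sigma_j|\le\epsilon_0/10,\qquad|\sigma_k-\sigma_j|\le2M^{-1.9j}.
\end{equation}
By~\eqref{eq:slope}, $(\partial_y+\sigma_j\partial_\theta)F^j=n_j$. We differentiate this identity in $\theta$ and take the scalar product with $\partial_\theta F^j/L_j^2$. This gives
\[
(\partial_y+\sigma_j\partial_\theta)\log L_j=-\partial_\theta\sigma_j+O(N_j/L_j^2).
\]
With~\eqref{eq:lipschitz}, we get $|(\partial_y+\sigma_k\partial_\theta)\log L_j|\le1/2$ on $G_k$, for all $j\le k$.

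Let $z\in A_N\cap D'$ with $\tau(z)=k+1>k_0$, and set $w_z:=M^{-1.5k}$. Let $\theta=f_z(y)$ be the integral curve of $\partial_y+\sigma_k\partial_\theta$ through $z$. By continuity it stays in $G_k$ for all $y\in[\epsilon_0,1-\epsilon_0]$, and each $L_j$, $j\le k$, stays within a factor $2$ of $L_j(z)$ along it. Since $N_jw_z=o(1)$, the same holds with a factor $4$ on the strip $|\theta-f_z(y)|\le4w_z$. On this strip,
\[
L_k\le4ML_{k+1}(z)<4M^{2+(1-\delta)k}\le M^{(1-\delta/2)k}.
\]
The strip is thus contained in $G_k\cap\widetilde A_N$.

\textbf{Step 2: the covering.} Choose $y_0\in[\epsilon_0,1-\epsilon_0]$ such that $\widetilde A_N\cap\{y=y_0\}$ has length at most $2p_N$. Among the intervals of center $f_z(y_0)$ and radius $w_z$, select a maximal disjoint family, in order of decreasing radius. The selected radii have sum at most $p_N$.

For every $z$ there is a selected $z'$ such that $w_{z'}\ge w_z$ and $|f_z-f_{z'}|\le2w_{z'}$ at $y_0$. As long as this difference is at most $4w_{z'}$, its derivative is at most $w_{z'}$, by~\eqref{eq:lipschitz}. So it never exceeds $3w_{z'}$. Hence $A_N\cap D'\cap\{\tau>k_0\}$ is covered by strips $|\theta-f_{z'}(y)|\le3w_{z'}$, of total width at most $6p_N$.

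The same holds for $F^*$, with curves $f^*$ in the coordinates $z^*=(\theta^*,y^*)$. On the square $[3\epsilon_0,1-3\epsilon_0]^2$, the map $z\mapsto(\theta-f(y),\,\theta^*-f^*(y^*))$ has a derivative close to the identity. It is injective, with Jacobian at least $1/2$. Two strips of the two families thus meet, in this square, in an area at most twice the product of their widths. Summing over the pairs gives $|B_N|\le C_*\epsilon_0+72p_N^2$.\qed

\subsubsection{Proof of Lemma~\ref{lem:bootstrap}}
Given an orbit, we call an interval of times $[a,b]$, of length $\ell:=b-a\in[2,N]$, an \emph{excursion} if there is a non-zero sequence $e_j=DF^j(z)e_0$ such that $\lambda_j:=\log_M|e_j|$ satisfies
\[
\lambda_j\ge\max(\lambda_a,\lambda_b)\qquad\text{for }a<j<b.
\]
Since $|\lambda_{j+1}-\lambda_j|\le1$, an excursion satisfies $|\lambda_a-\lambda_b|\le1$.

\textbf{Step 1: structure of an excursion.} Suppose that $z_j\in B_N$ for fewer than $\delta\ell$ times of the excursion. We show that $z_i\in E_n$ for some $i\in[a,b]$ and some $n\ge\ell/3\ge1/(3\delta)$.

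First, $\delta\ell>1$. Otherwise all the points of the excursion lie in $D$, and (a) and (b) force $\lambda_j$ to increase up to time $b$.

Let $i$ be the first time of $[a,b]$ with $z_i\notin A_N$, or $i=b$ if there is none. Let $i'$ be the last time with $z_{i'}^*\notin A_N^*$, or $i'=a$ if there is none. Every time $j$ with $i'<j<i$ has $z_j\in B_N$, so $i-i'\le\delta\ell+1$.

Let $m:=b-i$. At the point $z_i$ we have $M^{(1-\delta)t}\le L_t\le M^t$ for $t\le m$. Hence $|\sigma_m-\sigma_t|\le2M^{\delta-2(1-\delta)t}$. Write $e_i=\alpha\,\partial_\theta+\alpha'(\partial_y+\sigma_m\partial_\theta)$. By~\eqref{eq:slope} we have $|\alpha|L_m\le|e_b|$, and clearly $|\alpha'|\le|e_i|$. Therefore
\[
|e_{i+t}|\le M^{t-(1-\delta)m}\,|e_b|+3M^{\delta-(1-2\delta)t}\,|e_i|.
\]
Take $t=\lfloor(1-\delta)m\rfloor-1$. If $t\ge1$, the left-hand side is at least $|e_b|$, while the first term on the right is at most $|e_b|/M$. This gives
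\[
\lambda_i-\lambda_b\ge(b-i)-3\delta\ell-4,
\]
and this bound is trivial if $t<1$. The same argument for $F^*$ gives $\lambda_{i'}-\lambda_a\ge(i'-a)-3\delta\ell-4$. Using $i-i'\le\delta\ell+1$ and $\delta\ell>1$, we obtain
\[
\lambda_i-\lambda_a\ge(i-a)-11\delta\ell,\qquad\lambda_i-\lambda_b\ge(b-i)-11\delta\ell.
\]
It follows that $i-a$ and $b-i$ differ by at most $12\delta\ell$. Their minimum $n$ is at least $\ell/3$, and $\lambda_i-\lambda_{i\pm n}\ge(1-33\delta)n$. The orbit leaves $D_0$ fewer than $3\delta n$ times during the excursion. So $z_i\in E_n$.

\textbf{Step 2: measure of the excursions.} Let $X$ be the union of $\cO\setminus D_0$ and of the set of points for which time $0$ belongs to an excursion. By Step~1 and the maximal ergodic inequality,
\[
|X|\le C_*|B_N|+\sum_{n\ge1/(3\delta)}(6n+1)\,|E_n|.
\]

\textbf{Step 3: growth outside the excursions.} Let $z$ be such that, for every $k\ge1$, fewer than $\delta k/5$ times $j\in[0,k)$ have $z_j\in X$. By the maximal ergodic inequality, this excludes a set of area at most $5|X|/\delta$. Take $e_0=\partial_\theta$.

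Since $z\notin X$, we have $\lambda_1>\lambda_0=0$. Moreover $\lambda_j>0$ for $1\le j\le N$, because a first time $j$ with $\lambda_j\le0$ would make $[0,j]$ an excursion. Suppose that $\lambda_j<\lambda_{j-1}$ for some $j\le N$, and let $a$ be the last time before $j$ with $\lambda_a\le\lambda_j$. Then $[a,j]$ is an excursion, so $z_j\in X$.

Consequently, at each time $j\le N$ with $z_j\notin X$, the vector $e_j$ is nearly horizontal by (a), and $\lambda_{j+1}-\lambda_j\ge1-\delta/10$ by (b). At the other times the increment is at least $-1$. Thus, for $k\le N+1$,
\[
\lambda_k\ge(1-\delta/10)k-2\delta k/5=(1-\delta/2)k.
\]
This means that $z\notin\widetilde A_{N+1}$. Hence $|\widetilde A_{N+1}|\le5|X|/\delta$, which proves the lemma.\qed

\end{document}
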